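\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[subsection]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
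\newcommand{\sA}{\mathscr{A}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ee}{\mathbf{e}}

\begin{document}

\title[Slopes and Sturm bounds]{Slopes and Sturm bounds of Siegel modular forms in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a non-zero Siegel modular form of degree $g$ and weight $k$, over a field of any characteristic, vanishes to order at most $(g+4)k/27$ along the boundary. Hence the slope of the moduli stack of principally polarized abelian varieties has order $1/g$, uniformly in the characteristic. Modulo $p$, the previous bound on the order of vanishing was exponential in $g$. The proof is algebraic, and uses modular curves obtained by descent to force high multiplicities on the leading Fourier--Jacobi coefficient. As applications, we determine the slope in every characteristic for $g\leq 4$, and we give Sturm bounds modulo every prime which are quadratic in $g$ and involve a nearly optimal number of Fourier coefficients.
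\end{abstract}
\maketitle

\section{Introduction}

A non-zero elliptic modular form of level one and weight $k$ vanishes at infinity to order at most $k/12$. Sturm \cite{Sturm} showed that this remains true modulo every prime, so that a congruence between modular forms can be proved by a finite computation. For a Siegel modular form $f=\sum a(T)q^T$ of degree $g$ and level one over a field $K$, the order at infinity is
$$
\ord f=\min\{t_{11}: a(T)\neq 0\},\qquad T=(t_{il}),
$$
and the role of the number $12$ is played by the {\em slope} $s_g(K)$, the infimum of $k/\ord f$ over all non-zero cusp forms $f$ of all weights $k$. Geometrically, the slope measures how much of the boundary divisor can be subtracted from the Hodge class of the moduli stack $\sA_g$ without leaving the effective cone. In this article we determine its order of magnitude in every characteristic.

Over $\CC$ the problem has a long history. Eichler \cite{Eichler} and Poor--Yuen \cite{PY1} obtained lower bounds of order $g^{-2}$, and a dimension count of Tai \cite{Tai}, refined by Salvati Manni and Grushevsky \cite{Grushevsky}, gives $s_g(\CC)<4\pi^2e/g$. Very recently Bakker and Grushevsky \cite{BG} proved $s_g(\CC)\geq 2\pi^2/\sqrt[g]{(g+1)!}$, so that $s_g(\CC)$ has order $1/g$. These lower bounds rest on the geometry of numbers of period lattices. They do not pass to characteristic $p$, since the order of a form can increase under reduction. Modulo $p$, sharp results are known for $g=2$ (\cite{PY2}, \cite{CCK}, \cite{KT}). For general $g$ the best result known to us is that of Richter and Westerholt-Raum \cite{RR}: a form with $p$-integral coefficients vanishes modulo $p$ as soon as $a(T)\equiv 0$ for all $T$ with diagonal entries at most $(4/3)^gk/16$. This leaves the slope modulo $p$ anywhere between $16(3/4)^g$ and $4\pi^2e/g$. Our main result (Thm. \ref{thm:main}) is that
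\begin{equation}\label{eq:intro}
\frac{27}{g+4}\leq s_g(K)<\frac{4\pi^2e}{g}\qquad\text{for every $g\geq 1$ and every field $K$.}
\end{equation}
The two sides differ by a factor which tends to $3.97\ldots$ as $g\to\infty$.

Section \ref{sec:widths} concerns a single principally polarized abelian variety. We bound the multiplicity which a divisor can have at all $j$-torsion points at once, in terms of the {\em width} of the polarization, and we construct polarizations of small width in every dimension and characteristic. Over $\CC$, widths of abelian threefolds have been studied by Lozovanu \cite{Lozovanu}.

Section \ref{sec:curves} contains the main geometric step. The boundary of $\sA_g$ is swept out by abelian varieties of dimension $g-1$. Through each of their points of order $j$ prime to $p$ we construct a modular curve, by descending a line bundle along a maximal isotropic subgroup for its theta group. We compute the conormal bundle of this curve, and deduce that the leading Fourier--Jacobi coefficient of a form of weight $k$ and order $m$ has multiplicity at least $12m/j-k$ at the given point (Thm. \ref{thm:multiplicity}). There are two close precedents, both over $\CC$. Aoki, and then Li and Wang (\cite{LW}, \S 3), used the valence formula to force Jacobi forms of degree one to vanish at torsion points. Wang \cite{Wang} determined $s_6(\CC)$ by computing a conormal bundle along curves in the Prym locus and specializing to a fiber of the boundary; he also uses the case $j=1$ of the above estimate.

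In Section \ref{sec:slopes} we compare the two estimates. Taking $j$ close to $6m/k$ gives \eqref{eq:intro}. Taking $j=1$ gives the exact values
$$
s_3(K)=9,\qquad s_4(K)=8
$$
in every characteristic (Thm. \ref{thm:low}). These values are classical over $\CC$, whereas the lower bounds of \cite{RR}, for $p\geq 5$, are $7.5$ and about $5.6$.

In Section \ref{sec:sturm} we pass from slopes to finite sets of Fourier coefficients, by restricting Jacobi forms to torsion points as in \cite{RR}. The exponential bound $(4/3)^gk/16$ is replaced by
$$
\frac{g^2+9g+30}{216}\,k
$$
(Cor. \ref{cor:diagonal}). In fact a smaller set of coefficients suffices (Thm. \ref{thm:sturm}). For large $g$ and large even $k$ its cardinality is at most the dimension of the space of forms of weight $4k$, whereas no such set can be smaller than the dimension in weight $k$ (Prop. \ref{prop:optimal}).

We do not determine the limit of $g\,s_g(K)$, nor do we claim that the quadratic bound on diagonal entries has the optimal order. Over $\CC$ and for large $g$, the constant of \cite{BG} is about twice ours. The new content of \eqref{eq:intro} is therefore in positive characteristic.

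\subsection{Notation}
Throughout, $K$ is an algebraically closed field of characteristic $p\geq 0$; statements about other fields follow by extension of scalars. If $p=0$, every positive integer is considered prime to $p$. Points are closed points, and numerical equivalence of cycles is denoted by $\equiv$. We write $\mult_x$ for the order of vanishing of a section or divisor at a smooth point $x$, computed in an \'etale chart in the case of a stack. For matrices we put $T[V]={}^tVTV$, and we let $\ee(z)=e^{2\pi iz}$. Weights are positive integers.

\section{Widths of principal polarizations}\label{sec:widths}

\subsection{}
Let $(B,\theta)$ be a principally polarized abelian variety of dimension $n\geq 1$ over $K$. We view $\theta$ as the numerical class of a theta divisor, and use it to identify $B$ with its dual $B^t$.

\begin{definition}
The {\em width} $w(B)$ is the supremum of $\mult_0(F)/d$ over all integers $d>0$ and all effective divisors $F\equiv d\theta$ on $B$. We let $w_n$ be the infimum of $w(B)$ over all $(B,\theta)$ of dimension $n$, and we set $w_0=0$.
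\end{definition}

\begin{lemma}\label{lem:torsion}
Let $j$ be prime to $p$, and let $F\equiv d\theta$ be an effective divisor with multiplicity at least $r$ at every point of $B[j]$. Then $j^2r\leq d\,w(B)$.
\end{lemma}

\begin{proof}
Let $F'=[j]_*F$. Then $[j]^*F'$ is the sum of the $j^{2n}$ translates of $F$ by the points of $B[j]$. Since $[j]^*$ acts on numerical classes of divisors as multiplication by $j^2$, we get $F'\equiv j^{2n-2}d\,\theta$. Since $[j]$ is \'etale, we also get $\mult_0F'=\sum_{x\in B[j]}\mult_xF\geq j^{2n}r$.
\end{proof}

\begin{lemma}\label{lem:product}
For a product of principally polarized abelian varieties, $w(B_1\times B_2)\leq w(B_1)+w(B_2)$.
\end{lemma}

\begin{proof}
A numerically trivial line bundle on $B_1\times B_2$ lies in $\Pic^0(B_1)\times\Pic^0(B_2)$. Hence an effective divisor of class $d\theta$ is cut out by a section $s$ of some $\cL_1\boxtimes\cL_2$, with $\cL_i\equiv d\theta_i$. Choose bases $(u_a)$ of $H^0(\cL_1)$ and $(v_b)$ of $H^0(\cL_2)$ whose initial forms at the origin are linearly independent. The initial forms of the $u_a\otimes v_b$ are then linearly independent as well. Thus $\mult_0s$ is the minimum of $\mult_0u_a+\mult_0v_b$ over the terms occurring in $s$, and this is at most $d\,w(B_1)+d\,w(B_2)$.
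\end{proof}

\subsection{}
An elliptic curve has width $1$. In dimensions two and three we use Jacobians. The following bounds are known over $\CC$ (cf. \cite{Lozovanu}, \S 5), and we give a proof which is valid in every characteristic.

\begin{proposition}\label{prop:jacobians}
Let $J$ be the Jacobian of a smooth projective curve $C$ of genus $n$. If $n=2$, then $w(J)\leq 3/2$. If $C$ is a plane quartic, then $w(J)\leq 2$.
\end{proposition}

\begin{proof}
Let $\delta:C\times C\rightarrow J$ be the map $(x,y)\mapsto x-y$, let $\Delta$ be the diagonal, and let $\Phi$ be the sum of the two fiber classes. The Abel--Jacobi map is a closed immersion, so $\delta^{-1}(0)=\Delta$ as schemes. We have
$$
\Phi\cdot\Delta=2,\qquad \Delta^2=2-2n,\qquad \delta^*\theta\cdot\Phi=2n,\qquad \delta^*\theta\cdot\Delta=0.
$$

We first show that $Q:=3\Phi-\Delta$ is nef. Let $\cL$ be a line bundle of degree $3$ on $C$ with $h^0(\cL)=2$. The determinant of the evaluation map $H^0(\cL)\rightarrow H^0(\cL|_{x+y})$ is a section of $(\cL\boxtimes\cL)(-\Delta)$, and it vanishes at $(x,y)$ exactly when $h^0(\cL(-x-y))>0$. For any given $(x,y)$ we can choose $\cL$ so that this does not happen. If $n=2$, take $\cL$ general. If $n=3$, take $\cL=\Omega^1_C(-z)$, where $z$ is not on the line through $x$ and $y$ (the tangent line if $x=y$). So every point is avoided by an effective divisor of class $Q$, and $Q$ is nef.

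Now let $F\equiv d\theta$ be an effective divisor which does not contain $W:=\delta(C\times C)$, and let $r=\mult_0F$. Then $\delta^*F-r\Delta$ is effective. Intersecting with $Q$ gives $6nd-(2n+4)r\geq 0$, that is,
\begin{equation}\label{eq:notW}
r\leq \frac{3n}{n+2}\,d.
\end{equation}
If $n=2$ then $W=J$, and we are done.

Let $C$ be a plane quartic. Away from $\Delta$ the map $\delta$ is injective, because $C$ has no $g^1_2$, and unramified, because the canonical map is injective. So $\delta$ is birational onto $W$. Since $[-1]$ acts trivially on numerical classes of curves, $W$ has the same class as the push-forward of $C\times C$ under the sum map, which is $2\theta$. By the birational invariance of Segre classes (\cite{Fulton}, Prop. 4.2 and \S 4.3), $\mult_0W=-\Delta^2=4$. An arbitrary effective $F\equiv d\theta$ can be written as $aW+F'$, where $F'\equiv(d-2a)\theta$ is effective and does not contain $W$. By \eqref{eq:notW},
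$$
\mult_0F\leq 4a+\tfrac95(d-2a)\leq 2d. \qedhere
$$
\end{proof}

\begin{corollary}\label{cor:widths}
We have $w_1\leq 1$, $w_2\leq 3/2$, $w_3\leq 2$, and $w_n\leq(2n+1)/3$ for all $n\geq 0$.
\end{corollary}

\begin{proof}
Curves of genus two and smooth plane quartics exist over $K$. Apply Lemma \ref{lem:product} to a product of $\lfloor n/3\rfloor$ Jacobians of plane quartics and at most one Jacobian of dimension one or two.
\end{proof}

\subsection{Analytic Theory}
Over $\CC$, the divisors $F\equiv d\theta$ are the zero loci of translates of theta functions of order $d$, and the proof of Lemma \ref{lem:torsion} replaces such a function by the product of its $j$-torsion translates. The theta functions of order $d$ form a space of dimension $d^n$, and vanishing to order $r$ at the origin imposes $\binom{r+n-1}{n}$ conditions. Letting $d\to\infty$ gives $w(B)\geq(n!)^{1/n}>n/e$. The same count works over any field, so the linear growth in Cor. \ref{cor:widths} cannot be avoided.

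\section{Modular curves through torsion points of the boundary}\label{sec:curves}

\subsection{}
Let $g\geq 2$ and $n=g-1$. Let $\sA_g$ be the moduli stack of principally polarized abelian varieties of dimension $g$ over $K$, and let $\sX_n\rightarrow\sA_n$ be the universal abelian scheme. A smooth toroidal compactification of $\sA_g$ carries a semi-abelian scheme $G$ extending the universal family. Let $\sA_g'$ be the open substack over which $G$ has toric rank at most one, and let $\sD=\sA_g'\setminus\sA_g$. Let $\cE$ be the bundle of invariant differentials of $G$, and put $\omega=\det\cE$. We need the following facts from \cite{FC}, Ch. III, Thm. IV.5.7 and \S V.1 (see also \cite{Mumford:Kodaira} over $\CC$).

\begin{theorem}[Faltings--Chai]\label{thm:FC}\leavevmode
\begin{itemize}
\item[(a)] $\sA_g'$ is a smooth irreducible Deligne--Mumford stack, and $\sD$ is a smooth irreducible divisor. The Kodaira--Spencer map is an isomorphism $\Sym^2\cE\simeq\Omega^1_{\sA_g'}(\log\sD)$.
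\item[(b)] There is an \'etale double cover $\beta:\sX_n\rightarrow\sD$, sending $(B,x)$ to the point where $G$ is the extension of $B$ by $\GG_m$ of class $\pm x\in B^t$. On each fiber $B$ of $\sX_n$, the pull-back of $\omega$ is trivial and the pull-back of $\cO(-\sD)$ has class $2\theta$.
\item[(c)] Let $R$ be a discrete valuation ring over $K$, and let $A$ be a principally polarized abelian variety of dimension $g$ over its fraction field, with semistable reduction of toric rank one. Then the classifying map of $A$ extends to $\Spec R\rightarrow\sA_g'$, and $G$ pulls back to the connected N\'eron model. A local equation of $\sD$ has valuation $b_A(y,y)$, where $b_A$ is the monodromy pairing and $y$ generates the period lattice.
\end{itemize}
\end{theorem}

\begin{definition}
A {\em modular form} of degree $g$ and weight $k$ over $K$ is a section $f$ of $\omega^k$ over $\sA_g'$. If $f\neq 0$, its {\em order} $\ord f$ is its order of vanishing along $\sD$. For $g=1$ we use the stack of stable pointed curves of genus one and its cusp.
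\end{definition}

By the Koecher principle, for $g\geq 2$ every section of $\omega^k$ over $\sA_g$ is a modular form. A modular form has a Fourier expansion $\sum a(T)q^T$, indexed by half-integral positive semi-definite matrices, and $\ord f$ is the least $t_{11}$ with $a(T)\neq 0$ (\cite{FC}, \S V.1). We will also use the $q$-expansion principle of {\em loc. cit.}: a form is zero if its expansion is zero, and a complex form whose coefficients lie in a subring of $\CC$ is defined over that subring. The same holds in principal level $\ell\geq 3$ over $\ZZ[1/\ell,\zeta_\ell]$, where the moduli space is smooth with irreducible geometric fibers (\cite{FC}, Cor. IV.5.10).

\subsection{}\label{subsec:construction}
Fix $(B,\theta)$ of dimension $n$, and a point $x\in B$ of exact order $j$ prime to $p$. We construct a complete curve in $\sA'_g$ through $\beta(B,x)$.

Let $\pi:B_1\rightarrow B$ be the isogeny dual to $B\rightarrow B/\langle x\rangle$. Its kernel $H$ is cyclic of order $j$. Pushing out the extension $0\rightarrow H\rightarrow B_1\rightarrow B\rightarrow 0$ along characters of $H$ identifies $\Hom(H,\GG_m)$ with $\langle x\rangle\subseteq B^t$. Let $\chi:H\simeq\mu_j$ be the character corresponding to $x$.

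Let $\cL_1$ be the pull-back to $B_1$ of a line bundle of class $\theta$, and let $K(\cL_1)$ be the kernel of the associated polarization. This group has order $j^2$, it contains $H$, and the commutator pairing of the theta group of $\cL_1$ is a non-degenerate alternating pairing on it. Since $H$ is cyclic of order $j$, it follows that $K(\cL_1)\simeq(\ZZ/j\ZZ)^2$.

Choose a multiple $N\geq 3$ of $j$ which is prime to $p$. Let $X$ be a connected component of the complete modular curve of full level $N$ over $K$, let $\fc$ be its reduced divisor of cusps, and put $Y=X\setminus\fc$. Let $E\rightarrow Y$ be the universal elliptic curve, with zero section $o$, and let $\lambda$ be the Hodge line bundle on $X$. The Kodaira--Spencer map of $E$ is an isomorphism $\lambda^2\simeq\Omega^1_X(\log\fc)$, and at each cusp $E$ is a Tate curve whose parameter has valuation $N$ (\cite{DR}). The divisor of the discriminant therefore gives
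\begin{equation}\label{eq:cusps}
N\deg\fc=12\deg\lambda>0.
\end{equation}

The group scheme $E[j]$ is constant over $Y$. Fix a cusp $c_0$. The Tate uniformization at $c_0$ singles out a subgroup $\mu_j\subseteq E[j]$. By completing generators of $\mu_j$ and of $H$ to bases, we can extend $\chi^{-1}:\mu_j\simeq H$ to an isomorphism
$$
\psi:E[j]\stackrel{\simeq}\longrightarrow K(\cL_1)
$$
which inverts the commutator pairings of $\cO_E(j\,o)$ and $\cL_1$. The graph $\Gamma_\psi$ is then maximal isotropic for the commutator pairing of $\cM:=\cO_E(j\,o)\boxtimes\cL_1$ on $E\times B_1$. So, \'etale locally on $Y$, the theta group of $\cM$ splits over $\Gamma_\psi$, and each splitting descends $\cM$ to a line bundle of degree one on
$$
A:=(E\times B_1)/\Gamma_\psi
$$
(\cite{Mumford:AV}, \S 23; for the statement over a base see \cite{Candelori}, Thm. 2.1.1). The resulting principal polarization is determined by its pull-back to $E\times B_1$. It is thus independent of the splitting, and defined over $Y$.

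\begin{proposition}\label{prop:curve}
The classifying map of $A$ extends to a morphism $\iota:X\rightarrow\sA_g'$ with the following properties:
\begin{itemize}
\item[(i)] $\iota^*\cE\simeq\lambda\oplus\cO_X^{\oplus n}$, and in particular $\iota^*\omega\simeq\lambda$;
\item[(ii)] $\iota(c_0)=\beta(B,x)$;
\item[(iii)] $\deg\iota^*\sD=\frac{12}{j}\deg\lambda$;
\item[(iv)] $d\iota:\iota^*\Omega^1_{\sA_g'}(\log\sD)\rightarrow\Omega^1_X(\log\fc)$ is surjective, with kernel
$$
\cN\simeq\lambda^{\oplus n}\oplus\cO_X^{\oplus n(n+1)/2}.
$$
\end{itemize}
\end{proposition}

\begin{proof}
Since $A$ is isogenous to $E\times B_1$, it has semistable reduction of toric rank one at every cusp. So $\iota$ exists by Thm. \ref{thm:FC} (c).

(i) The isogeny $\rho:E\times B_1\rightarrow A$ has kernel killed by $j$, so $\rho'\rho=[j]$ for some isogeny $\rho'$. Both $\rho$ and $\rho'$ extend to the connected N\'eron models over $X$. As $j$ is invertible in $K$, the extension of $\rho$ is \'etale, and it induces an isomorphism on invariant differentials.

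(ii) Over $c_0$, the map $\rho$ is an \'etale isogeny $\GG_m\times B_1\rightarrow G_{\iota(c_0)}$. Its kernel consists of the specializations of those points of $\Gamma_\psi$ which extend to the connected N\'eron model, so it is the graph of $\chi^{-1}:\mu_j\rightarrow H$. Hence $G_{\iota(c_0)}$ is the push-out of $B_1$ along $\pm\chi$, which is the extension of $B=B_1/H$ of class $\pm x$. The polarization induced on $B$ pulls back to that of $\cL_1$, so it is $\theta$.

(iii) We work over the completed local ring at a cusp. Let $\Lambda_E$ and $\Lambda_A$ be the period lattices, with generators $y_E$ and $y_A$. The principal polarizations identify these lattices with the character groups of the tori in the Raynaud extensions. The map $i:E\rightarrow A$ is a closed immersion, because $\Gamma_\psi$ meets $E\times\{0\}$ trivially. So $i$ induces an isomorphism between the two one-dimensional tori, and $i^*:\Lambda_A\rightarrow\Lambda_E$ is an isomorphism. We may assume that $i^*y_A=y_E$. The polarization of $A$ restricts to $j$ times that of $E$, so $i^*i_*=j$ and $i_*y_E=jy_A$. By functoriality of the monodromy pairing,
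$$
j\,b_A(y_A,y_A)=b_A(i_*y_E,y_A)=b_E(y_E,i^*y_A)=N.
$$
By Thm. \ref{thm:FC} (c) we get $\iota^*\sD=(N/j)\,\fc$, and (iii) follows from \eqref{eq:cusps}.

(iv) By (i) and Thm. \ref{thm:FC} (a),
$$
\iota^*\Omega^1_{\sA_g'}(\log\sD)\simeq\Sym^2(\lambda\oplus\cO_X^{\oplus n})=\lambda^2\oplus\lambda^{\oplus n}\oplus\cO_X^{\oplus n(n+1)/2},
$$
and under this identification $d\iota$ is the Kodaira--Spencer map of $A$. Over $Y$, the isogeny $\rho$ induces an isomorphism on de Rham cohomology which respects the Hodge filtration, the Gauss--Manin connection and the polarization pairing. So $d\iota$ is also the Kodaira--Spencer map of $E\times B_1$, polarized by $\cM$. Since $B_1$ is constant, this map is zero on the last two summands. On $\lambda^2$ it is the Kodaira--Spencer map of $E$, up to a power of $j$. This description holds over $Y$, hence over $X$, and (iv) follows.
\end{proof}

\subsection{}
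To use the curve $\iota$ we must allow for forms which vanish identically on it. We do so by taking the first non-zero term of the Taylor expansion. We phrase this in terms of principal parts, so that no factorials occur.

\begin{lemma}\label{lem:jets}
Let $\sM$ be a smooth irreducible Deligne--Mumford stack over $K$, and let $s$ be a non-zero section of a line bundle $\cL$ on $\sM$. Let $\iota:X\rightarrow\sM$ be a generically unramified morphism from a smooth connected curve, and put $r=\min_{c\in X}\mult_{\iota(c)}s$. Then $\iota^*(\cL\otimes\Sym^r\Omega^1_{\sM})$ has a non-zero global section whose value at a general point lies in $\iota^*\cL\otimes\Sym^r(\ker d\iota)$.
\end{lemma}

\begin{proof}
Since $\sM$ is smooth, the bundles of principal parts fit into an exact sequence
$$
0\rightarrow\cL\otimes\Sym^r\Omega^1_{\sM}\rightarrow\cP^r(\cL)\rightarrow\cP^{r-1}(\cL)\rightarrow 0,
$$
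where $\cP^{-1}=0$. Pull back the $r$-jet of $s$ to $X$. Its image in $\iota^*\cP^{r-1}(\cL)$ vanishes at every point of the reduced curve $X$, so it is zero. We obtain a section of $\iota^*(\cL\otimes\Sym^r\Omega^1_{\sM})$, whose value at $c$ is the term of degree $r$ of $s$ at $\iota(c)$. By semicontinuity, $\mult_{\iota(c)}s=r$ for general $c$, so this section is non-zero.

Near a general point, and in an \'etale chart, the image of $X$ is a smooth curve with ideal $I$, and $I/I^2$ pulls back to $\ker d\iota$. Let $a$ be maximal such that $s\in I^a\cL$. Then $s$ defines a non-zero section of $\cL\otimes\Sym^a(I/I^2)$. Wherever this section does not vanish, it is the initial form of $s$. Hence $a=r$, and the initial form at a general point lies in the required subspace.
\end{proof}

\begin{theorem}\label{thm:multiplicity}
Let $f\neq 0$ be a modular form of degree $g\geq 2$, weight $k$ and order $m$ over $K$, viewed as a section $s$ of $\omega^k(-m\sD)$. Let $(B,x)$ be a point of $\sX_{g-1}$ such that $x$ has exact order $j$ prime to $p$. Then
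$$
\mult_{\beta(B,x)}s\geq\frac{12m}{j}-k.
$$
\end{theorem}

\begin{proof}
Let $\iota$ be the curve of Prop. \ref{prop:curve}. It is generically unramified by (iv). Apply Lemma \ref{lem:jets} to $\cL=\omega^k(-m\sD)$, and compose with the map from $\iota^*\Omega^1_{\sA_g'}$ to $\iota^*\Omega^1_{\sA_g'}(\log\sD)$, which is an isomorphism over $Y$. We get a non-zero section of
$$
\iota^*\cL\otimes\Sym^r\iota^*\Omega^1_{\sA_g'}(\log\sD).
$$
It lies in the subbundle $\iota^*\cL\otimes\Sym^r\cN$ at a general point, and therefore everywhere. By (iv), $\Sym^r\cN$ is a direct sum of line bundles $\lambda^a$ with $0\leq a\leq r$. So some $\iota^*\cL\otimes\lambda^a$ has a non-zero section, and by (i) and (iii)
$$
0\leq\deg(\iota^*\cL\otimes\lambda^a)\leq\Big(k-\frac{12m}{j}+r\Big)\deg\lambda.
$$
Thus $r\geq 12m/j-k$. By (ii) and the definition of $r$, we have $\mult_{\beta(B,x)}s\geq r$.
\end{proof}

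\subsection{Analytic Theory}
Over $\CC$, write the Fourier--Jacobi expansion of $f$ as
$$
f\begin{pmatrix}\tau&{}^tz\\ z&Z'\end{pmatrix}=\sum_{l\geq m}\phi_l(Z',z)\,\ee(l\tau),\qquad z\in\CC^{n}.
$$
The pull-back of $s$ under $\beta$ is $\phi_m$. For a suitable period matrix $Z'$ of $B$, the curve $\iota$ is obtained by fixing $Z'$ and $z={}^t(1/j,0,\ldots,0)$, and letting $\tau$ vary. The period lattice meets the first coordinate axis in $\ZZ+j\tau\ZZ$. So the local equation $\ee(\tau)$ of the boundary is a $j$-th root of the Tate parameter of $E$, as in Prop. \ref{prop:curve} (iii). For $j=1$, let $r$ be the degree of the first non-zero term in the Taylor expansion of $f$ at $z=0$. As a function of $\tau$, this term is a modular form of weight $k+r$ for $\SL_2(\ZZ)$, and it is divisible by $\ee(m\tau)$. The valence formula gives $k+r\geq 12m$, which is Thm. \ref{thm:multiplicity} in this case.

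\section{Slopes}\label{sec:slopes}

\subsection{}
We now compare the lower bound of Thm. \ref{thm:multiplicity} with the upper bound of Lemma \ref{lem:torsion}.

\begin{theorem}\label{thm:key}
Let $f\neq 0$ be a modular form of degree $g\geq 1$, weight $k$ and order $m$ over $K$. For every positive integer $j$ prime to $p$,
\begin{equation}\label{eq:key}
j\,(12m-jk)\leq 2m\,w_{g-1}.
\end{equation}
\end{theorem}

\begin{proof}
For $g=1$ this follows from $12m\leq k$, which is obtained by taking degrees on the curve $X$ of \eqref{eq:cusps}. We may therefore assume that $g\geq 2$ and $m>0$. Put $n=g-1$, and let $\phi$ be the pull-back to $\sX_n$ of the section $s$ of $\omega^k(-m\sD)$. By the definition of $m$, we have $\phi\neq 0$.

Let $B_0$ be any principally polarized abelian variety of dimension $n$. Choose a multiple $N\geq 3$ of $j$ prime to $p$. The moduli space of level $N$ is an irreducible quasi-projective variety, so it contains an irreducible curve joining $B_0$ to a point over which $\phi$ is not identically zero. After normalizing this curve, we obtain a principally polarized abelian scheme $\cB\rightarrow U$ over a smooth connected curve such that $\cB_{u_0}=B_0$ for some $u_0\in U$, the group scheme $\cB[j]$ is constant, and $\phi|_{\cB}\neq 0$.

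Let $F$ be the divisor of $\phi|_{\cB}$ with its vertical components removed. Then $F$ contains no fiber, and $F_u\equiv 2m\theta$ for every $u\in U$, by Thm. \ref{thm:FC} (b). For general $u$, the divisor $F_u$ is cut out by the pull-back of $s$ to $\cB_u$. Every point of $\cB_u[j]$ has order dividing $j$, and multiplicities do not decrease under pull-back. So Thm. \ref{thm:multiplicity} shows that $F_u$ has multiplicity at least $12m/j-k$ at each of these points. By semicontinuity along the sections of $\cB[j]$, the same holds for $F_{u_0}$. Lemma \ref{lem:torsion} now gives
$$
j^2\Big(\frac{12m}{j}-k\Big)\leq 2m\,w(B_0),
$$
and we take the infimum over $B_0$.
\end{proof}

\subsection{}
Recall that $s_g(K)$ is the infimum of $k/\ord f$ over the non-zero forms $f$ of degree $g$ over $K$ with $\ord f>0$, where $k$ is the weight of $f$. Upper bounds for it come from characteristic zero.

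\begin{lemma}\label{lem:reduction}
We have $s_g(K)\leq s_g(\CC)$.
\end{lemma}

\begin{proof}
The space of complex forms of weight $k$ has a basis of forms with integral coefficients (\cite{FC}, \S V.1). The subspace of forms of order at least $m$ is cut out by the vanishing of Fourier coefficients, so it is defined over $\QQ$. If it is non-zero, it contains a form whose coefficients are integers with no common factor. By the $q$-expansion principle this form is defined over $\ZZ$. Its image over $K$ is non-zero, and has order at least $m$.
\end{proof}

\begin{theorem}\label{thm:main}
For every $g\geq 1$ and in every characteristic,
$$
\frac{27}{g+4}\leq s_g(K)\leq\frac{4\pi^2}{\sqrt[g]{2\zeta(2g)\,g!}}<\frac{4\pi^2e}{g}.
$$
\end{theorem}

\begin{proof}
Over $\CC$, the middle inequality is \cite{Grushevsky}, Thm. 5.19 (see also \cite{BG}, Thm. 1.2); for $g=1$ both sides equal $12$. It holds over $K$ by Lemma \ref{lem:reduction}. The last inequality follows from $g!\geq(g/e)^g$.

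For the lower bound, let $f\neq 0$ have weight $k$ and order $m$, and put $\mu=m/k$. We must show that $\mu\leq(g+4)/27$. This is clear if $6\mu<1$, so assume that $6\mu\geq 1$. One of the positive integers $\lfloor 6\mu\rfloor$ and $\lfloor 6\mu\rfloor+1$ is prime to $p$. Call it $j$, so that $|j-6\mu|\leq 1$. Dividing \eqref{eq:key} by $k$, we get
$$
2\mu\,w_{g-1}\geq j(12\mu-j)=36\mu^2-(j-6\mu)^2\geq 36\mu^2-1\geq 36\mu^2-6\mu.
$$
Hence $18\mu\leq w_{g-1}+3$. By Cor. \ref{cor:widths} we have $w_{g-1}\leq(2g-1)/3$, and so $\mu\leq(g+4)/27$.
\end{proof}

In low degree the choice $j=1$ gives sharp results.

\begin{theorem}\label{thm:low}
In every characteristic, $s_g(K)=12,\ 10,\ 9,\ 8$ for $g=1,2,3,4$ respectively.
\end{theorem}

\begin{proof}
For $j=1$, the inequality \eqref{eq:key} gives $s_g(K)\geq 12-2w_{g-1}$. By Cor. \ref{cor:widths}, the right-hand side is at least $12,10,9,8$ respectively. Over $\CC$ these slopes are attained by the discriminant, by Igusa's forms $\chi_{10}$ and $\chi_{18}$, and by the Schottky form. Their weights are $12,10,18,8$, and their orders are $1,1,2,1$ (see \cite{GIMS}, \S 3). We conclude by Lemma \ref{lem:reduction}.
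\end{proof}

\section{Sturm bounds}\label{sec:sturm}

\subsection{}
In this section $p$ is a prime. Let $\cO$ be the localization of the ring of integers of a number field, contained in $\CC$, at a prime $\fp$ above $p$. We enlarge the number field whenever necessary, and let $K$ be an algebraic closure of $\cO/\fp$. For a complex modular form $f=\sum a(T)\ee(\tr TZ)$ with coefficients in $\cO$, the {\em support} of $f$ will mean the set of $T$ with $a(T)\notin\fp$.

Fix positive real numbers $c_h\geq 1/s_h(K)$, for $h\geq 1$. By Thm. \ref{thm:main}, we may take
\begin{equation}\label{eq:ch}
c_h=\frac{h+4}{27}
\end{equation}
for all $p$. By Thm. \ref{thm:low}, we may also take $c_1,\ldots,c_4=\frac1{12},\frac1{10},\frac19,\frac18$. If a form of level one, degree $h$ and weight $k$ has non-empty support, its reduction is a non-zero modular form over $K$. So
\begin{equation}\label{eq:slope}
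\text{its support contains a matrix $T$ with $t_{11}\leq c_hk$.}
\end{equation}

By completing squares, a positive semi-definite $g\times g$ matrix can be written as
\begin{equation}\label{eq:jacobi}
T={}^tU\diag(d_1,\ldots,d_g)\,U,
\end{equation}
where $U=(u_{il})$ is real and upper triangular, with diagonal entries $1$. The {\em pivots} $d_i=d_i(T)$ are given by
$$
d_i(T)=\min_{v\in\RR^{i-1}}T[{}^t(v,1,0,\ldots,0)].
$$
In particular, $d_i(T)$ depends only on the upper left $i\times i$ block of $T$.

\begin{definition}
Let $\cS_{g,k}$ be the set of half-integral positive semi-definite $g\times g$ matrices which admit a decomposition \eqref{eq:jacobi} with
$$
d_i\leq c_{g-i+1}\,k\quad(1\leq i\leq g),\qquad |u_{il}|\leq\tfrac12\quad(1\leq i<l\leq g).
$$
\end{definition}

\begin{theorem}\label{thm:sturm}
Let $f$ be a modular form of weight $k$ for $\Sp_{2g}(\ZZ)$ with coefficients in $\cO$. If $a(T)\in\fp$ for all $T\in\cS_{g,k}$, then $a(T)\in\fp$ for all $T$.
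\end{theorem}

The proof chooses the pivots one at a time. The inductive step uses the restriction to torsion points of \cite{RR}, \S 2, with matrix index.

\begin{lemma}\label{lem:step}
Let $1\leq i<g$, and let $M$ be the upper left $i\times i$ block of a matrix in the support of $f$. Then the support contains a matrix $T$ with upper left block $M$ and with $d_{i+1}(T)\leq c_{g-i}\,k$.
\end{lemma}

\begin{proof}
Put $h=g-i$, and consider the Fourier--Jacobi coefficient
$$
\phi(Z',z)=\sum_{R,P}a(T)\,\ee\big(\tr(PZ')+\tr({}^tRz)\big),\qquad T=\begin{pmatrix}M&R/2\\ {}^tR/2&P\end{pmatrix}.
$$
Here $Z'$ lies in the Siegel space of degree $h$, and $z$ is an $i\times h$ matrix. This is a Jacobi form of weight $k$ and index $M$. Let $\ell\neq p$ be an odd prime. For a pair $\xi,\eta$ of $i\times h$ matrices with entries in $\frac1\ell\ZZ$, put
\begin{equation}\label{eq:torsion}
\begin{aligned}
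\phi_{\xi,\eta}(Z')&=\ee\big(\tr(M[\xi]Z')\big)\,\phi(Z',\xi Z'+\eta)\\
&=\sum_{R,P}a(T)\,\ee\big(\tr({}^tR\eta)\big)\,\ee\Big(\tr\big(T\big[\tbinom{\xi}{I_h}\big]Z'\big)\Big).
\end{aligned}
\end{equation}
Each exponent occurs only finitely many times, because $T$ is semi-definite. We use the transformation laws of Jacobi forms (\cite{Ziegler}, Thm. 1.5). Up to $2\ell^2$-th roots of unity, $\phi_{\xi,\eta}$ depends only on $(\xi,\eta)$ modulo integral matrices, and $\phi_{\xi,\eta}|_k\gamma$ equals $\phi_{(\xi,\eta)\gamma}$ for $\gamma\in\Sp_{2h}(\ZZ)$. So the functions
$$
\Psi_{\xi,\eta}:=\phi_{\xi,\eta}^{\,2\ell^2}
$$
are modular forms of principal level $\ell$ and weight $2\ell^2k$, and they are permuted by $\Sp_{2h}(\ZZ)$. After adjoining $\zeta_\ell$, their coefficients lie in $\cO$.

By assumption there is a block $P$ for which the Laurent polynomial $\sum_Ra(T)y^R$, in $ih$ variables, is non-zero modulo $\fp$. If $\ell$ is large enough, it does not vanish modulo $\fp$ at some tuple of $\ell$-th roots of unity. So $\phi_{0,\eta}$ is non-zero modulo $\fp$ for some $\eta$. Formal Fourier series over $K$ with semi-definite exponents form a domain, so $\Psi_{0,\eta}$ is also non-zero modulo $\fp$. The group $\Sp_{2h}(\ZZ)$ acts on the moduli space of level $\ell$ over $\cO$, and its special fiber is irreducible. By the $q$-expansion principle, all the forms $\Psi_{(0,\eta)\gamma}$ are therefore non-zero modulo $\fp$.

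Let $\Psi$ be the product of the $\Psi_{\xi',\eta'}$ as $(\xi',\eta')$ runs over the orbit of $(0,\eta)$ modulo integral matrices. It is a form of level one and degree $h$ with non-empty support. It is a product of a certain number $b$ of series \eqref{eq:torsion}, and has weight $bk$. By \eqref{eq:slope}, its support contains a matrix whose $(1,1)$ entry is at most $c_hbk$. This matrix is a sum of $b$ matrices of the form $T[\binom{\xi}{I_h}]$, where each $T$ lies in the support of $f$ and has upper left block $M$. One of these summands has $(1,1)$ entry at most $c_hk$. That entry has the form $T[{}^t(v,1,0,\ldots,0)]$ with $v\in\QQ^i$, so it is at least $d_{i+1}(T)$.
\end{proof}

\begin{proof}[Proof of Thm. \ref{thm:sturm}]
Suppose that the support of $f$ is not empty. By \eqref{eq:slope}, it contains a matrix with $d_1\leq c_gk$. Applying Lemma \ref{lem:step} for $i=1,\ldots,g-1$ in turn, we find a matrix $T$ in the support with $d_i(T)\leq c_{g-i+1}k$ for all $i$. Let $V$ be an integral upper triangular matrix with diagonal entries $1$. Then $a(T[V])=a(T)$, and replacing $T$ by $T[V]$ replaces $U$ by $UV$ in \eqref{eq:jacobi}, without changing the pivots. For a suitable $V$, all entries of $UV$ above the diagonal have absolute value at most $1/2$. Then $T[V]$ lies in both $\cS_{g,k}$ and the support.
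\end{proof}

\subsection{}
We deduce a bound on diagonal entries, in the form of \cite{RR}. The norm argument of \cite{Sturm} extends it to all levels, including those divisible by $p$.

\begin{corollary}\label{cor:diagonal}
Let $\Gamma\subseteq\Sp_{2g}(\ZZ)$ be a congruence subgroup of index $\nu$, and let $f$ be a modular form of weight $k$ for $\Gamma$ with coefficients in $\cO$. Suppose that $a(T)\in\fp$ for all $T$ such that
$$
t_{ll}\leq\frac{g^2+9g+30}{216}\,\nu k\qquad(1\leq l\leq g).
$$
Then $a(T)\in\fp$ for all $T$.
\end{corollary}

\begin{proof}
Use the constants \eqref{eq:ch}. For $T\in\cS_{g,k}$ we have
$$
t_{ll}=d_l+\sum_{i<l}d_iu_{il}^2\leq\Big(c_{g-l+1}+\frac14\sum_{i<l}c_{g-i+1}\Big)k.
$$
The right-hand side increases with $l$, since $c_h/4>1/27$ for all $h$. For $l=g$ it equals
$$
\frac{k}{27}\Big(5+\frac14\sum_{h=2}^g(h+4)\Big)=\frac{g^2+9g+30}{216}\,k.
$$
By Thm. \ref{thm:sturm}, this proves the case $\nu=1$.

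In general, suppose that $f$ has non-empty support. Each translate $f|_k\gamma$, for $\gamma\in\Gamma\backslash\Sp_{2g}(\ZZ)$, has coefficients in a number field with bounded denominators (\cite{Shimura}). We rescale the translates other than $f$ so that they have coefficients in $\cO$ and non-empty support. The product of all $\nu$ of them has level one, weight $\nu k$ and non-empty support. By the first case, this support contains a matrix whose diagonal entries satisfy the stated bound. That matrix is a sum of positive semi-definite matrices, one of which lies in the support of $f$. This summand satisfies the same bound, contrary to the hypothesis.
\end{proof}

\subsection{Analytic Theory}
Finally, we compare the size of $\cS_{g,k}$ with the dimension of the space $M_k^{(g)}$ of complex modular forms of level one, degree $g$ and weight $k$. Put $D=g(g+1)/2$. By Hirzebruch--Mumford proportionality (see \cite{Tai}, \S 2), as $k\to\infty$ through even integers,
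\begin{equation}\label{eq:dimension}
\dim M_k^{(g)}\sim v_g\,k^{D},\qquad v_g=2^{(g-1)(g-2)/2}\prod_{h=1}^g\frac{2\zeta(2h)\,(h-1)!}{(2\pi)^{2h}}.
\end{equation}

\begin{proposition}\label{prop:optimal}
Any set of matrices with the property stated in Thm. \ref{thm:sturm} has at least $\dim M_k^{(g)}$ elements. On the other hand,
$$
\#\cS_{g,k}\leq\prod_{h=1}^g(2c_hk+1)^h.
$$
With the constants \eqref{eq:ch}, there is an absolute constant $g_0$ such that, for every $g\geq g_0$,
$$
\#\cS_{g,k}\leq\dim M_{4k}^{(g)}
$$
for all sufficiently large even $k$.
\end{proposition}

\begin{proof}
The forms with integral coefficients make up a lattice of rank $\dim M_k^{(g)}$. The coefficients indexed by a set as in Thm. \ref{thm:sturm} define an injective linear map on the reduction of this lattice modulo $p$. This proves the first claim.

For the second, choose $T\in\cS_{g,k}$ one row at a time. For $l\geq i$ we have
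$$
t_{il}=d_iu_{il}+\sum_{a<i}d_au_{ai}u_{al},
$$
and, by induction on $i$, the sum is determined by the first $i-1$ rows of $T$. Put $h=g-i+1$. Each of the $h$ entries $t_{il}$ with $l\geq i$ is thus an element of $\frac12\ZZ$ in a prescribed interval of length $c_hk$. There are at most $2c_hk+1$ choices for each.

For the last claim, Stirling's formula gives
$$
\log\frac{\prod_{h=1}^g(2c_h)^h}{v_g}=\sum_{h=1}^g\Big(h\log\frac{4\pi^2e}{27}+O(\log(h+1))\Big)=D\log\frac{4\pi^2e}{27}+O(g\log(g+1)).
$$
Since $4\pi^2e/27<3.98$, the right-hand side is less than $D\log 4$ for large $g$. The claim follows from \eqref{eq:dimension}.
\end{proof}

\end{document}
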